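# Global well-posedness and exponential stability for three-dimensional Navier–Stokes flow with a dynamic contact line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Tice and Yang proved an a priori decay estimate for a viscous fluid with a dynamic contact line in a three-dimensional vessel. Their theorem assumes that a sufficiently regular solution exists and stays small. We prove unconditional stability for every equilibrium contact angle in $(0,\pi)$. Every small perturbation that satisfies the constraints of the problem generates a unique global solution, with no compatibility condition on the stresses or on time derivatives. The solution becomes smooth at once, both away from the contact line and along it. It decays at every exponential rate below the spectral gap of the linearized problem.

## 1. Introduction

### The problem

We use the setting of [1]. The vessel is a bounded connected open set with smooth wall. Above a level $x_3=h_0$ it is a vertical cylinder over a smooth bounded domain $D\subset\mathbb R^2$. Write $\Gamma=\partial D$ and let $\nu$ be its outer normal.

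Let $\zeta\in C^\infty(\overline D)$ be a capillary equilibrium lying above $h_0$, with contact line below the rim and any contact angle in $(0,\pi)$. The fluid domain $\Omega(t)$ consists of the lower part of the vessel together with $\{x\in D,\ h_0<x_3<\zeta(x)+\eta(x,t)\}$. Put

$$\mathbb S=pI-\mu(\nabla v+\nabla v^T),\qquad N=(-\nabla(\zeta+\eta),1),$$

$$\mathbf F(\xi)=\sigma\Big(\frac{\nabla\zeta+\xi}{\sqrt{1+|\nabla\zeta+\xi|^2}}-\frac{\nabla\zeta}{\sqrt{1+|\nabla\zeta|^2}}\Big).$$

The equations are

$$
\begin{cases}
\partial_tv+v\cdot\nabla v+\operatorname{div}\mathbb S=0,\quad \operatorname{div}v=0&\text{in }\Omega(t),\\
\mathbb SN=(g\eta-\operatorname{div}\mathbf F(\nabla\eta))N,\quad\partial_t\eta=v\cdot N&\text{on the free surface},\\
v\cdot n=0,\quad(\mathbb Sn)_{\tan}=\beta v&\text{on the wall},\\
W(\partial_t\eta)+\mathbf F(\nabla\eta)\cdot\nu=0&\text{on }\Gamma .
\end{cases}\tag{1.1}
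$$

Here $\mu,\sigma,\beta>0$, and $W$ is smooth with $W(0)=0$ and $\kappa=W'(0)>0$. The matrix $K=D_\xi\mathbf F(0)$ is symmetric and positive definite. On gravity we assume only

$$g>-g_c,\qquad g_c=\min\Big\{\int_DK\nabla\varphi\cdot\nabla\varphi:\ \int_D\varphi=0,\ \int_D\varphi^2=1\Big\}>0.\tag{1.2}$$

### Best previous results

The best result known to us for (1.1) is the Main Theorem of Guo, Tice and Yang [1]. It assumes $g>0$ and uses an energy $\mathcal E$ containing at least four temporal and angular derivatives. It states that a sufficiently regular solution on $[0,T)$ with $\sup_{[0,T)}\mathcal E$ small satisfies an energy–dissipation inequality and $\mathcal E(t)\le Ce^{-\lambda t}\mathcal E(0)$. The construction of solutions, for a class of compatible data, is left there to future work.

In two dimensions, Guo and Tice [2] proved a priori estimates. Guo, Tice, Wu, Yang and Zheng [3] then proved global well-posedness under compatibility conditions involving two time derivatives. Yang [4] treated two-dimensional drops. Gnann, Knüpfer, Lam, Masmoudi and Sauer [5] treated two-dimensional Stokes flow with a small fixed angle. In three dimensions, the well-posedness theories of Wilke [6] and Watanabe [7] fix the angle at $\pi/2$.

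### What is new

The theorem in Section 2 gives the following for (1.1).

1. Global existence, uniqueness, Lipschitz dependence and exponential decay, from smallness of the initial data alone.
2. Rough data. It suffices that $v_0\in H^{2+r}$ and $\eta_0\in H^{5/2+r}$ for some $r>0$, and one derivative less is needed transversally to the boundary. The data need not satisfy the stress conditions.
3. Instantaneous smoothing, and decay of temporal and tangential derivatives of every order.
4. Every decay rate below the linear spectral gap, under (1.2). This includes zero gravity.

Our norms differ from $\mathcal E$. We do not estimate the $W^{2,q}$ slice norms of [1], and we do not use its Main Theorem.

### Method and credit

We prove an energy-level resolvent estimate that is uniform in the spectral parameter $\lambda$. A stationary argument then gains $s>0$ space derivatives at the cost of a factor $|\lambda|^{1/2}$. Placing $\frac12+s$ time derivatives on the energy level pays for this factor. With one tangential derivative added, the resulting spaces are Banach algebras, and a contraction argument applies.

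Several ingredients come from elsewhere.

- The use of the Piola and Laplace transforms follows Beale [8].
- Solving for the velocity with prescribed normal trace, and then for the surface, follows [2].
- The use of a derivative along the contact line, Lemma 3, and the case $\theta=0$ of Lemma 4 are from [1].
- Šneĭberg's theorem [9] is used to gain regularity as in [10].
- Section 7 uses Angenent's parameter trick [11].

Standard facts about Sobolev spaces are used freely [12]. We write $\|\cdot\|_\rho$ for the $H^\rho$ norm. For $\rho>0$, $H^{-\rho}$ denotes the dual of $H^\rho$. The subscript "av" means zero average.

## 2. Formulation and main theorem

### Fixed domain

Extend $\zeta$ smoothly to $\mathbb R^2$ with $\inf\zeta>h_0$. Let $\Omega$ be the set of $(x,y)$ such that $(x,y+\zeta(x))$ lies in the equilibrium fluid domain. Then $\Omega\subset\{y<0\}$, and $\Omega\cap\{y>-2\ell\}=D\times(-2\ell,0)$ for small $\ell\in(0,1)$.

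The boundary of $\Omega$ consists of the top $\Sigma=D\times\{0\}$, identified with $D$, and the wall $S$. They meet along $\Gamma$. Put

$$\gamma w=w_3|_\Sigma,\qquad V^\rho=\{w\in H^\rho(\Omega)^3:\operatorname{div}w=0,\ w\cdot n=0\text{ on }S\},$$

$$\mathbb V=\{w\in V^1:\gamma w\in H^1(D)\}.$$

Extend $\nu$ smoothly to $\mathbb R^2$. Decrease $\ell$ so that $x+y\varrho\in D$ whenever $x\in\overline D$, $-\ell\le y<0$ and $|\varrho-\nu(x)|\le\frac12$. Fix $\chi\in C_c^\infty(-\ell,\ell)$ equal to $1$ near $0$, and $\phi\in C_c^\infty(\{|\varrho|<\frac12\})$ with integral $1$. Define

$$Tf(x,y)=\chi(y)\int_{\mathbb R^2}\phi(\varrho-\nu(x))f(x+y\varrho)\,d\varrho .$$

Then $Tf|_\Sigma=f$. Set

$$\bar\eta=T\eta,\quad\Phi=(x,y+\zeta+\bar\eta),\quad A=D\Phi,\quad J=\det A=1+\partial_y\bar\eta,\quad M=A/J .$$

If $\bar\eta\in C^1(\overline\Omega)$ and $J>0$, then $\Phi$ is a diffeomorphism of $\Omega$ onto $\Omega(t)$. Our velocity unknown is the Piola transform $u$, defined by

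$$v\circ\Phi=U:=Mu.$$

We have $\operatorname{div}u=J(\operatorname{div}v)\circ\Phi$ and $v\cdot N=\gamma u$, and tangency to the wall is preserved.

Test (1.1) with $(Mw)\circ\Phi^{-1}$, where $w\in\mathbb V$, and integrate by parts in $\Omega(t)$ and in $D$. This gives

$$\partial_t\eta=\gamma u,\tag{2.1}$$

$$\int_\Omega \mathcal I\cdot w+\int_\Omega Q:\nabla(Mw)+\beta\int_S j_S\,U\cdot Aw+\int_D\big(g\eta\,\gamma w+\mathbf F(\nabla\eta)\cdot\nabla\gamma w\big)+\int_\Gamma W(\gamma u)\,\gamma w=0.\tag{2.2}$$

Here $j_S$ is the area element on $S$ of the map $(x,y)\mapsto(x,y+\zeta)$, and

$$\mathcal I=A^T\big(\partial_tU+J^{-1}((u-\partial_t\bar\eta\,e_3)\cdot\nabla)U\big),\qquad Q=\mu J\big(\nabla U A^{-1}+(\nabla UA^{-1})^T\big)A^{-T}.$$

Let $A_0$ be $A$ at $\eta=0$, and put $\mathfrak m(u,w)=\int_\Omega A_0u\cdot A_0w$. Let $\mathfrak a(u,w)$ be the sum of the second and third terms of (2.2) at $\eta=0$. Put

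$$\mathfrak b(\eta,\varphi)=\int_D(g\eta\varphi+K\nabla\eta\cdot\nabla\varphi).$$

These three forms are symmetric. They are coercive on $L^2$, on $H^1$ (by Korn's inequality and $\beta>0$), and on $H^1_{\rm av}$ (by (1.2)), respectively.

Call $\lambda\in\mathbb C$ an *eigenvalue* if some nonzero $(u,\eta)\in\mathbb V\times H^1_{\rm av}$ satisfies $\lambda\eta=\gamma u$ and

$$\lambda\mathfrak m(u,w)+\mathfrak a(u,w)+\mathfrak b(\eta,\gamma w)+\kappa\int_\Gamma\gamma u\,\gamma w=0\qquad(w\in\mathbb V).$$

The *spectral gap* is $\omega_*=\inf\{-\operatorname{Re}\lambda:\lambda\text{ an eigenvalue}\}$.

### Function spaces

A *tangent field* is a smooth vector field on $\overline\Omega$ that is tangent to both $S$ and $\Sigma$. It restricts to $D$ and to $\Gamma$. Choose finitely many tangent fields $Z_1,\dots,Z_n$ that generate all others over $C^\infty(\overline\Omega)$, and let $Z_0$ be the identity. For $O=\Omega,D,\Gamma$ put

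$$H^\rho_Z(O)=\{f:Z_if\in H^\rho(O),\ 0\le i\le n\}.$$

The fields act componentwise on vectors and by transposition on functionals. Note that $H^{\rho+1}\subset H^\rho_Z$.

For $0<s\le\frac14$ put $a=\frac12+s$ and

$$\mathcal X^j(O)=H^a(\mathbb R;H^j_Z(O))\cap L^2(\mathbb R;H_Z^{j+s}(O)),\qquad\mathcal U=\mathcal X^1(\Omega)\cap H^{1+s}(\mathbb R;H^0_Z(\Omega)).$$

Since $(1-s)a>\frac12$, interpolation gives

$$\mathcal X^j\subset H^{(1-s)a}(\mathbb R;H_Z^{j+s^2})\subset C_b(\mathbb R;H^{j+s^2}_Z).\tag{2.3}$$

A *solution of class $s$* on a finite interval $(0,t_*)$ is a pair $(u,\eta)$ with the following properties.

- $u$, $\eta$ and $\gamma u|_\Gamma$ are restrictions of elements of $\mathcal U$, $\mathcal X^{3/2}(D)$ and $\mathcal X^0(\Gamma)$.
- $u(t)\in V^1$, $\int_D\eta=0$ and $J>0$.
- (2.1) holds, and (2.2) holds for all $w\in\mathbb V$, for almost every $t$.

A global solution is a solution on every finite interval $(0,t_*)$.

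**Theorem.** *We have $\omega_*>0$, and there is $s_0\in(0,\frac14]$ with the following property. Let*

$$0<r\le\tfrac14,\qquad 0<s<\min(s_0,r^2/2),\qquad0<\omega<\omega_*.$$

*There are $\delta,C>0$ such that the following holds. Suppose that*

$$\operatorname{div}u_0=0,\quad u_0\cdot n=0\text{ on }S,\quad\int_D\eta_0=0,\quad W(\gamma u_0)+\mathbf F(\nabla\eta_0)\cdot\nu=0\text{ on }\Gamma,\tag{2.4}$$

*and that $\epsilon_0:=\|u_0\|_{H_Z^{1+r}}+\|\eta_0\|_{H_Z^{3/2+r}}\le\delta$. Then:*

**(i) Existence and decay.** *There is a global solution of class $s$ with initial value $(u_0,\eta_0)$, and*

$$\|u(t)\|_{H_Z^{1+s^2}}+\|\eta(t)\|_{H_Z^{3/2+s^2}}\le C\epsilon_0e^{-\omega t}\qquad(t\ge0).\tag{2.5}$$

*The same estimate bounds the difference of two such solutions by the difference of their data. Moreover $\|v(t)\|_{L^\infty}+\|\eta(t)\|_{C^1(\overline D)}\le C\epsilon_0e^{-\omega t}$.*

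**(ii) Uniqueness.** *Every solution of class $s$ on an interval $(0,t_*)$ with these data coincides with this one. It is not assumed small.*

**(iii) Smoothing.** *For every $t_0>0$, every $j\ge0$ and every product $Z^\alpha$ of tangent fields,*

$$\sup_{t\ge t_0}e^{\omega t}\big(\|\partial_t^jZ^\alpha u(t)\|_{1+s^2}+\|\partial_t^jZ^\alpha\eta(t)\|_{3/2+s^2}\big)<\infty .$$

**(iv) Classical solution.** *There is a pressure $p$ such that, for $t>0$, the triple $(v,p,\eta)$ is smooth up to the boundary away from the contact line and satisfies (1.1) pointwise. The contact line is a smooth curve that moves smoothly.*

**On the data.** The conditions (2.4) are incompressibility, impermeability, the volume constraint and the contact law. They are necessary for a volume-preserving solution with $v$ and $\nabla\eta$ continuous up to $t=0$.

If $\eta_0\in H^{5/2+r}(D)$ and $v_0\in H^{2+r}(\Omega(0))$ are small, then $\Phi\in H^{3+r}$ by Lemma 1 below. The chain rule then shows that $u_0$ is small in $H^{2+r}\subset H_Z^{1+r}$.

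Every small smooth $\eta_0$ of zero mean occurs. Choose a small smooth $\varphi$ of zero mean with $W(\varphi)=-\mathbf F(\nabla\eta_0)\cdot\nu$ on $\Gamma$. Solve $\Delta\psi=\varphi$, $\partial_\nu\psi=0$, and take $u_0=(-\chi'(y)\nabla\psi,\chi(y)\varphi)$. One may add any small $w\in V^1\cap H^{1+r}_Z$ with $\gamma w=0$ on $\Gamma$.

## 3. Tools

Smooth multipliers, derivatives and traces have their usual mapping properties on the spaces $H_Z^\rho$. Indeed, their commutators with tangent fields are operators of the same type.

A tangent field $Z$ has a flow $\Psi_\varepsilon$ on $\overline\Omega$, which restricts to a flow $\psi_\varepsilon$ on $\overline D$. Define

$$G_\varepsilon u=\det(D\Psi_\varepsilon)(D\Psi_\varepsilon)^{-1}\,u\circ\Psi_\varepsilon,\qquad G_\varepsilon\eta=\det(D\psi_\varepsilon)\,\eta\circ\psi_\varepsilon .$$

These are strongly continuous groups on the spaces $H^\rho$ and $H_Z^\rho$. They preserve $V^\rho$, $\mathbb V$ and zero averages, and $\gamma G_\varepsilon=G_\varepsilon\gamma$.

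The generator is the Lie derivative $\mathcal L_Z$, which is $Z$ plus a smooth multiplier. Hence, for $f\in H^\rho$, we have $Zf\in H^\rho$ if and only if $\|G_\varepsilon f-f\|_\rho=O(\varepsilon)$. The corresponding bounds are equivalent up to $\|f\|_\rho$.

**Lemma 1 (extension).** *Let $\rho\ge0$.*

*(a) $T:H^\rho_Z(D)\to H_Z^{\rho+1/2}(\Omega)$ and $yT:H^\rho_Z(D)\to H^{\rho+3/2}_Z(\Omega)$ are bounded. The same holds without the subscript $Z$.*

*(b) The operator $T_\varepsilon f=(TG_{-\varepsilon}f)\circ\Psi_\varepsilon$, from $H_Z^\rho$ to $H_Z^{\rho+1/2}$, depends smoothly on $\varepsilon$ in operator norm.*

*Proof.* Let $\mathcal P$ be the class of operators

$$T_pf=\int p(x,y,\varrho)f(x+y\varrho)\,d\varrho,$$

with $p$ smooth and supported where $y\in\operatorname{supp}\chi$ and $|\varrho-\nu(x)|\le\frac12$. They use only values of $f$ in $D$, so $f$ may be replaced by any extension to $\mathbb R^2$.

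For a kernel $p(\varrho)\in C_c^\infty$, the integral is a Fourier multiplier $m(y\xi)$ in $x$, with $m$ a Schwartz function. We have

$$\int_{|y|<1}|\partial_y^j[m(y\xi)]|^2dy\lesssim\langle\xi\rangle^{2j-1}.$$

So the multiplier maps $H^{k-1/2}(\mathbb R^2)$ to $H^k(\mathbb R^2\times(-1,1))$ for integers $k\ge0$. Interpolate, and expand a general $p$ in a Fourier series in $(x,y)$. This shows that each $T_p$ maps $H^\rho(D)$ to $H^{\rho+1/2}(\Omega)$.

We have $y(\nabla f)(x+y\varrho)=\nabla_\varrho[f(x+y\varrho)]$. Integrating by parts in $\varrho$ shows that the components of $\nabla(yT_p)$ lie in $\mathcal P$.

In the collar a tangent field has the form $Z=b(x,y)\cdot\nabla_x+c(x,y)y\partial_y$. Then

$$ZT_pf-T_pZf=T_{Zp}f+\int p\,\big[b(x,y)+cy\varrho-b(x+y\varrho,0)\big]\cdot(\nabla f)(x+y\varrho)\,d\varrho .$$

The bracket is $y$ times a smooth function, so this commutator also lies in $\mathcal P$. This proves (a).

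It also shows that $\partial_\varepsilon^kT_\varepsilon f=(T_{p_k}G_{-\varepsilon}f)\circ\Psi_\varepsilon$ with $T_{p_k}\in\mathcal P$. These operators are locally uniformly bounded, which proves (b). ∎

**Lemma 2 (products).** *Let $0<s\le\frac14$. On $\Omega$, the spaces $\mathcal X^1$ and $\mathcal U$ are Banach algebras, and multiplication is bounded as a map*

$$\mathcal X^1\times\mathcal X^0\to\mathcal X^0,\qquad\mathcal X^0\times\mathcal X^0\to\mathcal X^{-1}.$$

*The statements about $\mathcal X^j$ also hold for $H_Z^{j+s}(\Omega)$. Finally, $H_Z^{1+s}(\Omega)\subset C(\overline\Omega)$.*

*Proof.* We first work on $\mathbb R\times\mathbb R^3$, with frequencies $(\tau,\xi)$ and $\xi=(\xi_1,\xi')$. Let $\Theta=\langle\tau\rangle^a+\langle\xi\rangle^s$. Let $\varpi$ be either $\langle\xi\rangle$ or $\langle\xi\rangle+\langle\tau\rangle^{1/2}$. We claim that

$$\|\Theta\varpi^l\widehat{f_1f_2}\|_{L^2}\lesssim\|\Theta\varpi^i\hat f_1\|_{L^2}\|\langle\xi_1\rangle\Theta\varpi^j\hat f_2\|_{L^2}\tag{3.1}$$

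for $(i,j,l)=(1,1,1),(1,0,0),(0,1,0),(0,0,-1)$.

By duality we must bound a trilinear form on $L^2$ over three frequencies $(\tau^{(p)},\xi^{(p)})$ with sum zero. The weights are subadditive up to constants. Writing $\Theta_p,\varpi_p$ for their values at the $p$-th frequency, we get

$$\frac{\Theta_3}{\Theta_1\Theta_2}\lesssim\frac1{\min_p\Theta_p},\qquad\frac{\varpi_3^l}{\varpi_1^i\varpi_2^j}\lesssim\frac1{\min_p\varpi_p}.$$

Also $\Theta\ge\langle\tau\rangle^{(1-s)a}\langle\xi\rangle^{s^2}$. So the kernel of the form is at most a constant times

$$\sum_{p,q}\langle\tau^{(p)}\rangle^{-(1-s)a}\,\langle\xi_1^{(2)}\rangle^{-1}\,\langle\xi'^{(q)}\rangle^{-1-s^2}.$$

The three factors are square integrable on $\mathbb R$, $\mathbb R$ and $\mathbb R^2$. By Cauchy–Schwarz, a trilinear convolution form is bounded on $L^2$ if its kernel is an $L^2$ function of one of the three frequencies. Applying this successively in $\xi'$, $\xi_1$ and $\tau$ proves (3.1).

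Near each point of $\overline\Omega$ there are smooth coordinates in which $\Omega$ is $\mathbb R\times P$, where $P$ is a plane, half-plane or quadrant. A cutoff multiple of $\partial_1$ is then a tangent field. Localize, and extend by even reflection in the variables of $P$. This is bounded on $H^\rho$ for $0\le\rho<\frac32$. When $l=-1$, extend by zero instead, which is bounded for $0\le\rho<\frac12$. Both extensions commute with $\partial_1$.

Apart from the tangent fields, $\mathcal X^j$ has weight $\Theta\langle\xi\rangle^j$. The weight of $\mathcal U$ is equivalent to $\Theta(\langle\xi\rangle+\langle\tau\rangle^{1/2})$. In $Z(f_1f_2)=(Zf_1)f_2+f_1Zf_2$, each term has a factor with a tangential derivative to spare. So (3.1) gives the product estimates.

For the time-independent version, apply them to $\chi(t)f_1$ and $\chi(t)f_2$. The last embedding follows in the same charts from $\langle\xi_1\rangle^{-1}\langle\xi\rangle^{-1-s}\in L^2(\mathbb R^3)$. ∎

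**Lemma 3 (lifting).** *There is a linear map $E:H^{1/2}_{\rm av}(D)\to V^1$ with $\gamma E\varphi=\varphi$ and*

$$\|E\varphi\|_\rho\lesssim\|\varphi\|_{\rho-1/2}\qquad(\tfrac12\le\rho\le\tfrac32).$$

*Proof.* Let $|\nabla|$ be the square root of the Neumann Laplacian on $L^2_{\rm av}(D)$. Put

$$q=\chi(y)e^{y|\nabla|}\varphi,\qquad E\varphi=(\nabla_x|\nabla|^{-2}\partial_yq,\ q).$$

This field is divergence free and tangent to $S$, and $\gamma E\varphi=\varphi$. The spectral theorem gives

$$\||\nabla|^l\partial_y^jq\|_{L^2(\Omega)}\lesssim\||\nabla|^{j+l-1/2}\varphi\|_0 .$$

By elliptic regularity on $D$, $\|E\varphi\|_\rho\lesssim\||\nabla|^{\rho-1/2}\varphi\|_0$ for $\rho=0,2$, and hence for $0\le\rho\le2$. For $0\le l\le1$ the domain of $|\nabla|^l$ is $H^l_{\rm av}$. ∎

**Lemma 4 (capillary operator).** *Let $|\theta|\le\frac12$. The solution $\eta\in H^1_{\rm av}$ of*

$$\mathfrak b(\eta,\varphi)=f(\varphi)+\int_DR\cdot\nabla\varphi+\int_\Gamma k\varphi\qquad(\varphi\in H^1_{\rm av})$$

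*satisfies $\|\eta\|_{3/2+\theta}\lesssim\|f\|_{-1/2+\theta}+\|R\|_{1/2+\theta}+\|k\|_{H^\theta(\Gamma)}$.*

*Proof.* For $\theta=-\frac12$ this is the Lax–Milgram lemma. For $\theta=\frac12$ it is $H^2$ regularity for the conormal problem on the smooth domain $D$, after integrating the term with $R$ by parts. Interpolate. ∎

For $\frac34\le\rho\le\frac54$ let $V^\rho_0=\{w\in V^\rho:\gamma w=0\}$.

**Lemma 5 (Stokes regularity at the edge).** *The form $\mathfrak a$ is bounded on $H^{1+\theta}\times H^{1-\theta}$ for $|\theta|\le\frac14$. There is $s_0\in(0,\frac14]$ such that the following holds for $0<s\le s_0$. If $u\in V_0^1$ and $|\mathfrak a(u,w)|\le c\|w\|_{1-s}$ for all $w\in V^1_0$, then $\|u\|_{1+s}\lesssim c$.*

*Proof.* Boundedness follows from the trace theorem and from $\nabla:H^{1-\theta}(\Omega)\to H^\theta(\Omega)^*$ for $0\le\theta<\frac12$.

The double $\Omega^\sharp$ of $\Omega$ across $y=0$ is a smooth bounded domain. Extend $w_1,w_2$ evenly and $w_3$ oddly. This identifies $V_0^\rho$ with the reflection-symmetric fields in $H^\rho(\Omega^\sharp)^3$ that are divergence free and tangent to $\partial\Omega^\sharp$.

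These fields form the range of the Leray projection composed with symmetrization. The two projections commute, and both are bounded on every $H^\rho(\Omega^\sharp)$, $\rho\ge0$. Hence the spaces $V^\rho_0$ form a complex interpolation scale with dense inclusions, and so do their duals.

Šneĭberg's theorem [9] states that if an operator is bounded between two Banach couples, then the set of parameters in $(0,1)$ at which it is an isomorphism of the complex interpolation spaces is open. Apply it to

$$u\mapsto\mathfrak a(u,\cdot):V_0^{1+\theta}\to(V_0^{1-\theta})^*.$$

This map is an isomorphism at $\theta=0$ by coercivity, and hence for $|\theta|\le s_0$. The given functional therefore has a preimage in $V^{1+s}_0$. This preimage equals $u$, by injectivity on $V_0^1$. ∎

The contact angle enters through the coefficients of $\mathfrak a$, and so through $s_0$.

## 4. The resolvent estimate

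Fix $0<s\le s_0$. In this section functions are complex valued, and pairings are conjugate linear in the test function. Put

$$X=V^{1+s}\times H_{\rm av}^{3/2+s}(D),\qquad Y=H^{s-1}(\Omega)^3\times H^{1/2+s}(D)^2\times H^s(\Gamma)\times H^{1/2+s}_{\rm av}(D).$$

Let $X_Z$ and $Y_Z$ be the corresponding spaces built on $H^\rho_Z$. For $d=(F,R,k,h)\in Y$ and $w\in\mathbb V$ let

$$\langle d,w\rangle=F(w)+\int_DR\cdot\nabla\gamma w+\int_\Gamma k\,\gamma w .$$

Write $d\equiv d'$ if $h=h'$ and $\langle d,w\rangle=\langle d',w\rangle$ for all $w\in\mathbb V$. For $z=(u,\eta)$ define

$$L_\lambda z=\Big(\lambda\mathfrak m(u,\cdot)+\mathfrak a(u,\cdot)+g\int_D\eta\,\gamma(\cdot),\ \ K\nabla\eta,\ \ \kappa\gamma u|_\Gamma,\ \ \lambda\eta-\gamma u\Big).$$

Let $\Lambda=1+|\lambda|$. Let $\|\cdot\|_{-1,\lambda}$ be the norm dual to $\|w\|_1+\Lambda^{1/2}\|w\|_0$, and let $|\cdot|_\Gamma$ be the $L^2(\Gamma)$ norm. The energy-level norms are

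$$[z]_\lambda=\|u\|_1+\Lambda^{1/2}\|u\|_0+|\gamma u|_\Gamma+\|\eta\|_{3/2}+\Lambda\|\eta\|_{1/2},$$

$$[d]_\lambda=\|F\|_{-1,\lambda}+\|(R,h)\|_{1/2}+\Lambda^{1/2}\|(R,h)\|_0+|k|_\Gamma+|h|_\Gamma .$$

By interpolation, $\Lambda^{1/2}\|\eta\|_1\lesssim[z]_\lambda$. The full norms are

$$|||z|||_\lambda=\Lambda^a[z]_\lambda+\|z\|_X,\qquad|||d|||_\lambda=\Lambda^a[d]_\lambda+\|d\|_Y .$$

**Proposition 6.** *We have $\omega_*>0$. Let $0<\omega<\omega_*$. For $\operatorname{Re}\lambda\ge-\omega$ and $d\in Y$, the problem $L_\lambda z\equiv d$ has a unique solution $z=\mathcal S_\lambda d\in X$. The operator $\mathcal S_\lambda$ is holomorphic in $\lambda$. Uniformly in $\lambda$,*

$$|||z|||_\lambda\lesssim|||d|||_\lambda,\qquad\sum_{i=0}^n|||Z_iz|||_\lambda\lesssim\sum_{i=0}^n|||Z_id|||_\lambda.\tag{4.1}$$

*In particular $\mathcal S_\lambda$ maps $Y_Z$ to $X_Z$.*

*Proof.* Testing the equation with $E\varphi$, where $\varphi\in H^1_{\rm av}$, gives

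$$\mathfrak b(\eta,\varphi)=f(\varphi)+\int_DR\cdot\nabla\varphi+\int_\Gamma(k-\kappa\gamma u)\varphi,\tag{4.2}$$

where $f(\varphi)=F(E\varphi)-\lambda\mathfrak m(u,E\varphi)-\mathfrak a(u,E\varphi)$.

**Step 1: regularity.** We show that, for any $\lambda\in\mathbb C$, a solution in $V^1\times H^1_{\rm av}$ lies in $X$ and satisfies

$$\|z\|_X\lesssim\|d\|_Y+|\lambda|(\|u\|_0+\|\eta\|_1)\lesssim\|d\|_Y+\Lambda^{1/2}[z]_\lambda.\tag{4.3}$$

Let $c$ denote the middle expression. From $\gamma u=\lambda\eta-h$ we get $\|E\gamma u\|_{1+s}\lesssim\|\gamma u\|_{1/2+s}\lesssim c$. For $w\in V^1_0$,

$$\mathfrak a(u-E\gamma u,w)=F(w)-\lambda\mathfrak m(u,w)-\mathfrak a(E\gamma u,w)=O(c\|w\|_{1-s}).$$

Lemma 5 gives $\|u\|_{1+s}\lesssim c$. Then $|f(\varphi)|\lesssim c\|\varphi\|_{1/2-s}$ and $\|\gamma u\|_{H^s(\Gamma)}\lesssim c$. Lemma 4 applied to (4.2) gives $\|\eta\|_{3/2+s}\lesssim c$.

**Step 2: energy estimate.** We show that

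$$[z]_\lambda\lesssim[d]_\lambda\qquad(\operatorname{Re}\lambda\ge0).\tag{4.4}$$

Replacing $u$ by $u+Eh$ replaces $d$ by

$$\big(F+\lambda\mathfrak m(Eh,\cdot)+\mathfrak a(Eh,\cdot),\ R,\ k+\kappa h|_\Gamma,\ 0\big).$$

By Lemma 3 this changes both sides of (4.4) by $O([d]_\lambda)$. So assume $h=0$. Then $\gamma u=\lambda\eta$ and $u\in\mathbb V$. Put

$$B=\|u\|_1+\Lambda^{1/2}\|u\|_0+|\gamma u|_\Gamma+[d]_\lambda .$$

We first prove $[z]_\lambda\lesssim B$. By Lemma 3,

$$|f(\varphi)|\lesssim B\big(\|\varphi\|_{1/2}+\Lambda^{1/2}\|\varphi\|_0\big).$$

By Hahn–Banach, $f=f_1+f_2$ with $\|f_1\|_{-1/2}\lesssim B$ and $\|f_2\|_0\lesssim\Lambda^{1/2}B$. Lemma 4 with $\theta=0$ and $\theta=\frac12$ gives

$$\eta=\eta_1+\eta_2,\qquad\|\eta_1\|_{3/2}\lesssim B,\qquad\|\eta_2\|_2\lesssim\Lambda^{1/2}B.$$

If $|\lambda|\le1$, this proves $[z]_\lambda\lesssim B$. If $|\lambda|>1$, then $\Lambda\|\eta\|_{1/2}\lesssim\|\gamma u\|_{1/2}\lesssim B$. Extend $\eta_1,\eta_2$ to $\mathbb R^2$ by a common Sobolev extension operator, and split their sum at frequency $\Lambda$. This gives

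$$\|\eta\|_{3/2}\lesssim\Lambda\|\eta\|_{1/2}+\|\eta_1\|_{3/2}+\Lambda^{-1/2}\|\eta_2\|_2\lesssim B.$$

So $[z]_\lambda\lesssim B$ in both cases.

Now test the equation with $w=u$:

$$\lambda\mathfrak m(u,u)+\mathfrak a(u,u)+\bar\lambda\,\mathfrak b(\eta,\eta)+\kappa|\gamma u|_\Gamma^2=\langle d,u\rangle .$$

The term containing $R$ is at most $|\lambda|\,\|R\|_0\|\eta\|_1$. Hence $|\langle d,u\rangle|\lesssim[d]_\lambda[z]_\lambda$. Taking real parts gives

$$\|u\|_1^2+|\gamma u|^2_\Gamma\lesssim[d]_\lambda[z]_\lambda .$$

Next,

$$|\lambda|\,\|\eta\|_1^2\lesssim|\lambda|\,\|\eta\|_{1/2}\|\eta\|_{3/2}\lesssim\|u\|_1[z]_\lambda .$$

So the same identity gives $|\lambda|\,\|u\|_0^2\lesssim[d]_\lambda[z]_\lambda+\|u\|_1[z]_\lambda$. Altogether,

$$[z]_\lambda^2\lesssim B^2\lesssim[d]_\lambda^2+[d]_\lambda[z]_\lambda+[d]_\lambda^{1/2}[z]_\lambda^{3/2}.$$

Young's inequality proves (4.4).

**Step 3: solvability.** For $\lambda=1$, reduce to $h=0$ as above, so that $\eta=\gamma u$. The resulting form is coercive on $\mathbb V$ with the norm $\|w\|_1+\|\gamma w\|_1$. The Lax–Milgram lemma and Step 1 give a bounded operator $\mathcal S_1:Y\to X$.

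Put $\mathcal Kz=(\mathfrak m(u,\cdot),0,0,\eta)$. This operator is compact from $X$ to $Y$. The problem $L_\lambda z\equiv d$ is equivalent to

$$z+(\lambda-1)\mathcal S_1\mathcal Kz=\mathcal S_1d .$$

By the spectral theory of compact operators, the eigenvalues have no finite accumulation point. Away from them $\mathcal S_\lambda$ exists and is holomorphic. By (4.4), no eigenvalue has $\operatorname{Re}\lambda\ge0$.

The definitions give $[\mathcal Kz]_\lambda\lesssim\Lambda^{-1/2}[z]_\lambda$. Also $L_\lambda=L_{i\operatorname{Im}\lambda}+(\operatorname{Re}\lambda)\mathcal K$. By absorption, (4.4) therefore extends to all large $|\lambda|$ in any fixed strip $-\omega\le\operatorname{Re}\lambda\le0$. Each such strip contains only finitely many eigenvalues, so $\omega_*>0$.

Let $\omega<\omega_*$. For large $|\lambda|$, the first estimate in (4.1) follows from (4.3), (4.4) and $a\ge\frac12$. On the remaining compact set it follows from the continuity of $\mathcal S_\lambda$.

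**Step 4: tangential derivatives.** Let $Z=Z_i$. Define $G_\varepsilon d$ to have last component $G_\varepsilon h$ and to satisfy

$$\langle G_\varepsilon d,w\rangle=\langle d,G_{-\varepsilon}w\rangle .$$

Explicitly, replace $F$ by $F\circ G_{-\varepsilon}$ and change variables by $\psi_\varepsilon$ in the two integrals. The integral containing $R$ produces an extra term, with coefficient $O(\varepsilon)$, in which $\gamma w$ is not differentiated. We add that term to the first component. Then

$$|||G_\varepsilon d-d|||_\lambda\lesssim|\varepsilon|\big(|||d|||_\lambda+|||Zd|||_\lambda\big).$$

Let $C_\varepsilon=G_\varepsilon L_\lambda G_{-\varepsilon}-L_\lambda$. After the change of variables, the components of $C_\varepsilon z$ have the following form. Each $e$ denotes a smooth coefficient that is $O(\varepsilon)$ with all its derivatives.

- The first is the sum of $\lambda\int_\Omega eu\cdot w$, $\int_\Omega e(u,\nabla u)\cdot(w,\nabla w)$, $\int_Seu\cdot w$ and $\int_De(\eta,\nabla\eta)\gamma w$.
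- The second is $e(\eta,\nabla\eta)$.
- The third is $e\gamma u|_\Gamma$.
- The fourth is zero.

Since $\Lambda\|u\|_0\le\Lambda^a[z]_\lambda$, we get $|||C_\varepsilon z|||_\lambda\lesssim|\varepsilon|\,|||z|||_\lambda$. Now

$$L_\lambda(G_\varepsilon z-z)\equiv G_\varepsilon d-d-C_\varepsilon G_\varepsilon z.$$

Apply the first estimate in (4.1), divide by $\varepsilon$, and let $\varepsilon\to0$. This proves the second. ∎

## 5. The evolution problem

Fix $0<\omega<\omega_*$. Put

$$\mathcal R=\mathcal X^{1/2}(D)\cap H^{1+s}(\mathbb R;H^0_Z(D)),\qquad\mathcal H=\Big\{h\in\mathcal R:\int_Dh=0,\ h|_\Gamma\in\mathcal X^0(\Gamma)\Big\}.$$

Let $\mathcal F$ be the space of $F$ whose Fourier transform in time satisfies

$$\sum_i\int_{\mathbb R}\big(\langle\tau\rangle^a\|Z_i\hat F(\tau)\|_{-1,i\tau}+\|Z_i\hat F(\tau)\|_{s-1}\big)^2d\tau<\infty .$$

Since $\|F\|_{-1,\lambda}\le\min(\|F\|_{-1},\Lambda^{-1/2}\|F\|_0)$, we have

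$$\mathcal X^{-1}(\Omega)+H^s(\mathbb R;H^0_Z(\Omega))\subset\mathcal F.\tag{5.1}$$

The data space is $\mathbb F^s=\mathcal F\times\mathcal R^2\times\mathcal X^0(\Gamma)\times\mathcal H$. The solution space $\mathbb E^s$ consists of the pairs $(u,\eta)$ with $u(t)\in V^1$, $\int_D\eta=0$ and

$$u\in\mathcal U,\quad\gamma u|_\Gamma\in\mathcal X^0(\Gamma),\quad\eta\in\mathcal X^{3/2}(D),\quad\partial_t\eta\in\mathcal X^{1/2}(D),\quad\partial_t\eta-\gamma u\in\mathcal H .$$

**Convention.** From now on, elements of these spaces vanish for $t<-1$, and each listed quantity is multiplied by $e^{\omega t}$ before its norm is taken. The weighted norms dominate the unweighted ones, so Lemma 2 remains valid.

Let $L$ be $L_\lambda$ with $\lambda$ replaced by $\partial_t$. For time-dependent data, $\equiv$ is understood for almost every $t$.

**Proposition 7.** *Let $s\le s_0$. For $d\in\mathbb F^s$ there is a unique $z=\mathcal Sd\in\mathbb E^s$ with $Lz\equiv d$, and $\mathcal S$ is bounded. If $d\equiv0$ on $(-\infty,t_1)$, then $\mathcal Sd=0$ there.*

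*Proof.* Take the Laplace transform on the line $\operatorname{Re}\lambda=-\omega$, and put $\hat z(\lambda)=\mathcal S_\lambda\hat d(\lambda)$. Plancherel's theorem and (4.1) bound the first four quantities in the definition of $\mathbb E^s$. The fifth equals $h$. Uniqueness follows by the same transform, and it shows that real data give real solutions.

The operator $\mathcal S_\lambda:Y\to X$ is holomorphic and polynomially bounded on $\operatorname{Re}\lambda\ge-\omega$. By the Paley–Wiener theorem, if $d$ vanishes for $t<t_1$, then so does $z$. In particular $z$ vanishes for $t<-1$.

If only $d\equiv0$ for $t<t_1$, multiply $d$ by a smooth cutoff that equals $1$ for $t\ge t_1$ and $0$ for $t\le t_1-\varepsilon$. By uniqueness this does not change $z$. Let $\varepsilon\to0$. ∎

Define

$$\mathcal A(z)=\big(F,\ \mathbf F(\nabla\eta),\ W(\gamma u|_\Gamma),\ \partial_t\eta-\gamma u\big),$$

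where $F(w)$ is the sum of the first three terms of (2.2) and $g\int_D\eta\,\gamma w$. Then (2.1)–(2.2) say exactly that $\mathcal A(z)\equiv0$.

**Proposition 8.** *For $0<s\le\frac14$, the map $\mathcal A$ is smooth from a neighbourhood of $0$ in $\mathbb E^s$ to $\mathbb F^s$, with $\mathcal A(0)=0$ and $D\mathcal A(0)=L$. Moreover $F=F_1+F_2$, where $F_1\in\mathcal X^{-1}$ and $F_2\in H^s(\mathbb R;H_Z^0)$ depend smoothly on $z$.*

*Proof.* Let $\mathcal Y=\{f\in\mathcal X^1(\Omega):\partial_tf\in\mathcal X^0(\Omega)\}$. Then $\mathcal Y\subset\mathcal U$, and $\mathcal Y$ is a Banach algebra by Lemma 2 and the Leibniz rule. By Lemma 1,

$$\nabla\bar\eta\in\mathcal Y,\qquad\partial_t\bar\eta\in\mathcal X^1 .$$

Expand $1/J$ in a geometric series. Then $A$, $A^{-1}$, $M$ and $J^{-1}$ are each a fixed smooth function plus an element of $\mathcal Y$ that depends analytically on $z$.

*First component.* By Lemma 2, $U$ and $A^TU$ lie in $\mathcal U$, while $\nabla U$, $Q$ and $\partial_tA$ lie in $\mathcal X^0$. Put

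$$F_2=\partial_t(A^TU)\in H^s(\mathbb R;H_Z^0).$$

The remaining terms lie in $\mathcal X^{-1}$, as follows.

- $\mathcal I-F_2=-(\partial_tA^T)U+A^TJ^{-1}((u-\partial_t\bar\eta\,e_3)\cdot\nabla)U$ lies in $\mathcal X^0$.
- $\int Q:(M\nabla w)$ pairs an element of $\mathcal X^0$ with $\nabla w$.
- In $\int Q:((\nabla M)w)$, the factor $\nabla M$ is a smooth function plus an element of $\mathcal X^0$. We use $\mathcal X^0\times\mathcal X^0\to\mathcal X^{-1}$.
- The wall and gravity terms are bounded by the trace theorem.

So $F\in\mathcal F$ by (5.1). These terms are bounded multilinear expressions in analytic functions of $z$.

*Second component.* With $c=(1+|\nabla\zeta|^2)^{-1/2}$,

$$(1+|\nabla\zeta+\xi|^2)^{-1/2}=c\big(1+c^2(2\nabla\zeta\cdot\xi+|\xi|^2)\big)^{-1/2}.$$

The binomial series shows that $\mathbf F(\nabla_x\bar\eta)\in\mathcal Y$ depends analytically on $z$. Its trace on $\Sigma$ is $\mathbf F(\nabla\eta)$. The trace maps $\mathcal Y$ into $\mathcal R$, because $\|f|_\Sigma\|_0^2\lesssim\|f\|_0\|f\|_1$.

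*Third component.* We have

$$\mathcal X^0(\Gamma)=H^a(\mathbb R;H^1(\Gamma))\cap L^2(\mathbb R;H^{1+s}(\Gamma))\subset C_b(\mathbb R;H^1(\Gamma)).$$

Let $P$ be a smooth function with $P(0)=0$. The map $f\mapsto P(f)$ is Lipschitz on bounded sets of $H^1(\Gamma)$, and $\|P(f)\|_{1+s}\le C(\|f\|_\infty)\|f\|_{1+s}$. Since $a<1$, the $H^a$ norm is given by first differences. Hence $f\mapsto P(f)$ maps bounded sets of $\mathcal X^0(\Gamma)$ to bounded sets.

Taking $P(f)=f^2$ shows that this space is an algebra. The weight $e^{\omega t}$ is accommodated by writing $P(f)=fP_1(f)$ with $P_1$ smooth. Taylor's formula now shows that $f\mapsto W(f)$ is smooth.

The fourth component is linear and bounded by definition. The identity $D\mathcal A(0)=L$ follows from the definitions of $\mathfrak m$, $\mathfrak a$, $K$ and $\kappa$. ∎

Put $\mathcal N=L-\mathcal A$. Then $\mathcal N(0)=0$ and $D\mathcal N(0)=0$. So $\mathcal S\mathcal N$ has Lipschitz constant at most $\frac12$ on some ball $\mathbb B$ about $0$ in $\mathbb E^s$.

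## 6. Existence and uniqueness

### Proof of (i)

**A reference function.** Let $\Pi$ subtract the average over $D$. Define $z^*=(u^*,\eta^*)$ by

$$u^*(t)=\chi(t)u_0,\qquad\eta^*(t)=\chi(t)\eta_0+\Pi\big[t\,(T\gamma u_0)(\cdot,-|t|)\big].$$

The bracket is the odd extension of $yT\gamma u_0$, with $t$ in place of $y$. By Lemma 1, and since $2+r<\frac52$, it lies in $H^{2+r}(\mathbb R\times D)$. So do its derivatives along the $Z_i$.

Its time derivative therefore lies in $H^{1+r}(\mathbb R\times D)$, with trace in $H^{1/2+r}(\mathbb R\times\Gamma)$, again together with the $Z_i$ derivatives. Hence

$$\|z^*\|_{\mathbb E^r}\lesssim\epsilon_0,\qquad z^*(0)=(u_0,\eta_0),\qquad\partial_t\eta^*(0)=\gamma u_0 .$$

Write $\mathcal A(z^*)=(F_1+F_2,R,k,h)$, using Proposition 8 with $r$ in place of $s$. By (2.3),

$$F_1(0)\in H_Z^{-1+r^2},\qquad R(0)\in H_Z^{1/2+r^2},\qquad k(0)\in H^{r^2}_Z,$$

with norms $O(\epsilon_0)$. Moreover $h(0)=0$, and (2.4) says that $k(0)+R(0)\cdot\nu=0$ on $\Gamma$.

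**Cutting off the residual.** We construct $d^+\in\mathbb F^s$ with

$$d^+=0\ \ (t<0),\qquad d^+\equiv\mathcal A(z^*)\ \ (t>0),\qquad\|d^+\|_{\mathbb F^s}\lesssim\epsilon_0 .$$

Multiplication by $1_{t>0}$ is bounded on Hilbert-valued $H^b(\mathbb R)$ for $0\le b<\frac12$. For $\frac12<b<\frac32$ it is bounded on the functions that vanish at $0$. So it may be applied to $F_2$, and to

$$(F_1,R,k,h)-\chi(t)\,(F_1(0),R(0),k(0),0).$$

It remains to treat the subtracted term. By Green's formula and $k(0)+R(0)\cdot\nu=0$,

$$(F_1(0),R(0),k(0),0)\equiv(F_0,0,0,0),\qquad F_0(w)=F_1(0)(w)-\langle\operatorname{div}R(0),\gamma w\rangle .$$

Here $\operatorname{div}R(0)\in H_Z^{-1/2+r^2}(D)$, so $F_0\in H_Z^{-1+r^2}(\Omega)$. Interpolation gives

$$\|w\|_{1-r^2}\lesssim\Lambda^{-r^2/2}\big(\|w\|_1+\Lambda^{1/2}\|w\|_0\big),$$

and therefore $\|Z_iF_0\|_{-1,\lambda}\lesssim\Lambda^{-r^2/2}\epsilon_0$. The Fourier transform of $1_{t>0}\chi(t)e^{\omega t}$ is $O(\langle\tau\rangle^{-1})$. Thus

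$$\|1_{t>0}\chi F_0\|_{\mathcal F}^2\lesssim\epsilon_0^2\int_{\mathbb R}\big(\langle\tau\rangle^{2s-1-r^2}+\langle\tau\rangle^{-2}\big)d\tau\lesssim\epsilon_0^2,$$

because $2s<r^2$. This is the reason no condition on the initial stress is needed. Let $d^+$ be the sum of the three truncated pieces.

**The fixed point.** On the elements $\tilde z\in\mathbb E^s$ that vanish for $t<0$, consider the map

$$\tilde z\mapsto\mathcal S\big[\mathcal N(z^*+\tilde z)-\mathcal N(z^*)-d^+\big].$$

By Proposition 7 it preserves this subspace. For small $\delta$ it is a contraction of a ball of radius $C\epsilon_0$.

Let $\tilde z$ be the fixed point, and put $z=z^*+\tilde z$. Then $z(0)=(u_0,\eta_0)$. For $t>0$,

$$\mathcal A(z)=Lz^*+L\tilde z-\mathcal N(z)\equiv\mathcal A(z^*)-d^+\equiv0 .$$

Also $\|z\|_{\mathbb E^s}\lesssim\epsilon_0$, which gives (2.5) by (2.3). Lemmas 1 and 2 give the uniform bounds on $u$ and $\nabla\bar\eta$. In particular $J>0$, and the contact line stays below the rim.

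The function $z^*$ is linear in the data, and $d^+$ is obtained from smooth functions of $z^*$ by bounded linear operations. So the fixed point is a Lipschitz function of the data. ∎

### Proof of (ii)

Let $z'$ be another solution on $(0,t_*)$ with the same data. Let $[0,t_1]$ be the largest interval on which $z'=z$, and suppose $t_1<t_*$. Let $(\tilde u,\tilde\eta)$ equal $z'-z$ for $t>t_1$ and $0$ for $t\le t_1$.

The quantities $\tilde u$, $\gamma\tilde u|_\Gamma$, $\tilde\eta$ and $\partial_t\tilde\eta=\gamma\tilde u$ all vanish at $t_1$. The positive time exponents in their norms lie in $(\frac12,\frac32)$. So they keep their regularity across $t_1$. Put

$$\chi_\varepsilon(t)=\chi\Big(\frac{t-t_1}\varepsilon\Big),\qquad P_\varepsilon f=\partial_t\Big(\chi_\varepsilon\int_{t_1}^tf\Big),\qquad\tilde z_\varepsilon=(P_\varepsilon\tilde u,\ \chi_\varepsilon\tilde\eta).$$

Then $\partial_t(\chi_\varepsilon\tilde\eta)=P_\varepsilon\gamma\tilde u$, so $\tilde z_\varepsilon$ satisfies (2.1) exactly.

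Consider Hilbert-valued $H^b$ functions supported in $[t_1,\infty)$. On them, $P_\varepsilon$ and multiplication by $\chi_\varepsilon$ are bounded uniformly in $\varepsilon\le1$. For $b=0,1,2$ this is Poincaré's inequality on $(t_1,t_1+\varepsilon)$, and for intermediate $b$ it follows by interpolation. Both operators eventually annihilate any function that vanishes near $t_1$, and such functions are dense by translation. Hence $\tilde z_\varepsilon\to0$ in $\mathbb E^s$.

For small $\delta$, $z$ lies in the interior of $\mathbb B$. Then

$$\mathcal T\tilde z=\mathcal S[\mathcal N(z+\tilde z)-\mathcal N(z)]$$

is a contraction of a small ball, with fixed point $0$. Fix $\varepsilon$ so that $\tilde z_\varepsilon$ lies in this ball.

There is $t_2>t_1$ with $z+\tilde z_\varepsilon=z'$ on $(t_1,t_2)$. So $\mathcal A(z+\tilde z_\varepsilon)\equiv\mathcal A(z)$ on $(-\infty,t_2)$. By Proposition 7, $\mathcal T\tilde z_\varepsilon=\tilde z_\varepsilon$ on that interval. Since $\mathcal N$ is local in time, induction gives $\mathcal T^k\tilde z_\varepsilon=\tilde z_\varepsilon$ there for every $k$.

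Letting $k\to\infty$ shows that $z'=z$ up to time $t_2$. This contradicts the choice of $t_1$. ∎

## 7. Smoothing: proof of (iii)

### Time derivatives

Fix $t_0>0$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le t_0/2$ and to $1$ for $t\ge t_0$. For small $|\varepsilon|$ put

$$z^\varepsilon(t)=\big((1+\varepsilon\vartheta'(t))\,u(t+\varepsilon\vartheta(t)),\ \eta(t+\varepsilon\vartheta(t))\big).$$

The quantity $\partial_t\eta-\gamma u$ vanishes for $t>0$, so this substitution leaves it unchanged. Hence $z^\varepsilon\in\mathbb E^s$, and $z^\varepsilon\to z$ as $\varepsilon\to0$.

Let $c_\varepsilon=(1+\varepsilon\vartheta')^{-1}$. Define $\mathcal A^\varepsilon$ by replacing $u$ with $c_\varepsilon u$, and $\partial_t$ with $c_\varepsilon\partial_t$, in the first three components of $\mathcal A$. The estimates for those components in Proposition 8 did not use the condition $\partial_t\eta-\gamma u\in\mathcal H$. So $\mathcal A^\varepsilon(\cdot)$ is jointly smooth in $\varepsilon$ and its argument.

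By construction $\mathcal A^\varepsilon(z^\varepsilon)\equiv0$ for $t>0$, and $\mathcal A^\varepsilon(z^\varepsilon)=\mathcal A(z)$ for $t<t_0/2$. Therefore

$$\mathcal S\mathcal A^\varepsilon(z^\varepsilon)=\mathcal S\mathcal A(z).$$

The derivative $\mathcal SD\mathcal A(z)=\mathrm{Id}-\mathcal SD\mathcal N(z)$ is invertible. By the implicit function theorem, $\varepsilon\mapsto z^\varepsilon\in\mathbb E^s$ is smooth near $0$.

For $t\ge t_0$ we have $z^\varepsilon(t)=z(t+\varepsilon)$. So (2.3) gives, for every $j$,

$$\sup_{t\ge t_0}e^{\omega t}\|\partial_t^jz(t)\|_{H_Z^{1+s^2}\times H_Z^{3/2+s^2}}<\infty.\tag{7.1}$$

### Tangential derivatives

From now on $X_Z$ and $Y_Z$ are formed with $\theta=s^2$ in place of $s$. Split

$$\mathcal A(z)=\mathcal B(z)+(\mathcal I,0,0,\partial_t\eta).$$

The map $\mathcal B$ contains no time derivative. Repeat the proof of Proposition 8 with the time-independent part of Lemma 2. It shows that $\mathcal B$ is smooth near $0$ from $X_Z$ to $Y_Z$, with $D\mathcal B(0)=L_0$. It also shows that $\mathcal I\in H^\theta_Z$ is a smooth function of $(z,\partial_tz)\in X_Z\times X_Z$, for small $z$.

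Fix a tangent field $Z$, and put

$$z_\varepsilon(t)=(u_\varepsilon,\eta_\varepsilon)=G_\varepsilon z(t),\qquad\mathcal B_\varepsilon=G_\varepsilon\mathcal BG_{-\varepsilon},\qquad\mathcal I_\varepsilon=(D\Psi_\varepsilon)^T\,\mathcal I\circ\Psi_\varepsilon .$$

Testing (2.2) with $G_{-\varepsilon}w$ and applying $\mathcal S_0$ gives, for $t>0$,

$$\mathcal S_0\mathcal B_\varepsilon(z_\varepsilon)=-\mathcal S_0(\mathcal I_\varepsilon,0,0,\partial_t\eta_\varepsilon).\tag{7.2}$$

Change variables by $\Psi_\varepsilon$. Then $\mathcal B_\varepsilon$ and $\mathcal I_\varepsilon$ have the same form as $\mathcal B$ and $\mathcal I$, with coefficients that are smooth in $\varepsilon$ and with $T_\varepsilon$ in place of $T$. By Lemma 1(b), $\mathcal B_\varepsilon(\cdot)$ is jointly smooth. Likewise $\mathcal I_\varepsilon\in H_Z^\theta$ is a smooth function of $(\varepsilon,z_\varepsilon,\partial_tz_\varepsilon)$.

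By (2.5) and Proposition 6, the derivative of $\mathcal S_0\mathcal B_\varepsilon$ at $z_\varepsilon(t)$ is close to the identity of $X_Z$. This holds uniformly in $t$ when $\delta$ and $|\varepsilon|$ are small.

We claim that, for every $m$, the derivatives $\partial_\varepsilon^i\partial_t^jz_\varepsilon(t)$ with $i\le m$ and $j\ge0$ exist and are continuous in $X_Z$. For $m=0$ this follows from (7.1).

Assume the claim for $m$. Then $\mathcal I_\varepsilon$ has these derivatives in $H^\theta_Z$, and $\partial_t\eta_\varepsilon$ has them in $H_Z^{3/2+\theta}$. On both quantities, $\partial_\varepsilon$ acts as $Z$ plus a fixed smooth multiplier. Such an operator is bounded from $H_Z^\theta$ to $H_Z^{\theta-1}$, and from $H_Z^{3/2+\theta}$ to $H^{1/2+\theta}_Z$.

So the right side of (7.2) has the stated derivatives in $X_Z$ for $i\le m+1$. The implicit function theorem gives the claim for $m+1$.

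Now differentiate (7.2) and set $\varepsilon=0$. Each derivative of $z_\varepsilon$ is expressed, through a uniformly bounded inverse, in terms of derivatives treated earlier. Every term contains a decaying factor, because $\mathcal B_\varepsilon$ and $\mathcal I_\varepsilon$ vanish at the zero solution. Induction on $i$, and then on $j$, starting from (7.1), gives

$$\sup_{t\ge t_0}e^{\omega t}\|\partial_t^j\mathcal L_Z^iz(t)\|_{X_Z}<\infty .$$

This holds for every tangent field $Z$. The map $Z\mapsto\mathcal L_Z$ is linear, and $[\mathcal L_Z,\mathcal L_{Z'}]=\mathcal L_{[Z,Z']}$. Polarization and induction on the number of factors extend the bound to all products of Lie derivatives. Since $\mathcal L_Z-Z$ is a smooth multiplier, (iii) follows. ∎

## 8. The solution is classical: proof of (iv)

By (iii), $\eta$ is smooth on $D\times(0,\infty)$, and $\eta|_\Gamma$ is smooth on $\Gamma\times(0,\infty)$. For $y<0$ the operator $T$ has a smooth kernel. Hence $\Phi$ is smooth on $(\overline\Omega\setminus\Gamma)\times(0,\infty)$.

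Write $\mathcal A(z)=(F,R,k,0)$ for $t>0$, and keep $\theta=s^2$. By Section 7, $F\in H^{\theta-1}$ and $R\in H^{1/2+\theta}$ are smooth functions of $t$.

**Contact law.** For $\varphi\in H^1_{\rm av}$, test with $E\varphi$ and use Green's formula:

$$\int_\Gamma(k+R\cdot\nu)\varphi=\langle\operatorname{div}R,\varphi\rangle-F(E\varphi)=O(\|\varphi\|_{1/2-\theta}).$$

Functions in $C_c^\infty(D)$ of zero mean are dense in $H^{1/2-\theta}_{\rm av}$. Subtracting them from $\varphi$ does not change the left side. Hence $k+R\cdot\nu=0$. Since $u$ and $\nabla\eta$ are continuous, the last equation of (1.1) holds pointwise.

**Pressure.** The functional $w\mapsto F(w)-\langle\operatorname{div}R,\gamma w\rangle$ is bounded on

$$H_S=\{w\in H^1(\Omega)^3:w\cdot n=0\text{ on }S\},$$

and it vanishes on $\mathbb V$. The space $\mathbb V$ is dense in $V^1$: write $w=(w-E\gamma w)+E\gamma w$ and approximate $\gamma w$.

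The divergence maps $H_S$ onto $L^2(\Omega)$, with kernel $V^1$. Surjectivity follows from Bogovskiĭ's theorem together with one field that has nonzero flux through $\Sigma$. So the functional equals $\int_\Omega q\operatorname{div}w$ for a unique $q\in L^2(\Omega)$, which is smooth in $t$. Put $p=q\circ\Phi^{-1}$.

**Regularity.** At each $t>0$, the pair $(v,p)$ is a weak solution of the Stokes system in $\Omega(t)$, with force $-\partial_tv-v\cdot\nabla v\in L^2$. Away from the contact line it satisfies the traction and Navier conditions of (1.1) on smooth pieces of the boundary.

We use the standard local regularity theorem for these boundary problems [13]. If the force is in $H^{m-1}$ and the stress data are in $H^{m-1/2}$, with $m\ge1$, then the velocity is in $H^{m+1}$ and the pressure is in $H^m$, locally up to the boundary.

Differentiate the equations on $\Omega$ in time. Each pair $\partial_t^j(u,q)$ solves the same system, transported by $\Phi(\cdot,t)$. Its data are built from lower time derivatives of $(u,q)$, from $\partial_t^{j+1}u$, and from first-order convective terms.

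Suppose that all $\partial_t^j(u,q)$ lie locally in $H^m\times H^{m-1}$ away from $\Gamma$. This is true for $m=1$, and all $\partial_t^ju$ are bounded by (7.1). The regularity theorem, with induction on $j$, then gives the same statement for $m+1$.

Hence $(v,p)$ is smooth away from the contact line, and (1.1) holds pointwise. This completes the proof of the theorem. ∎
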